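\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\alp}{\alpha}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\bx}{\bar{x}}
\newcommand{\by}{\bar{y}}
\newcommand{\hx}{\hat{x}}

\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Error bounds of optimal order]{Error bounds of optimal order for
finite difference schemes for degenerate Isaacs equations with separated
diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
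Krylov proved that monotone finite difference schemes for degenerate
Bellman equations converge at the optimal rate $h^{1/2}$. We show that
$1/2$ is also the correct exponent for a large class of non-convex
degenerate Isaacs equations in any dimension. The operator is the sum of a
part that is convex in the Hessian and a part that is concave in the
Hessian. The coefficients are Lipschitz, the lower order terms need no
convexity, and an obstacle is allowed. The error is $O(h^{1/2})$ when one
player controls the diffusion, and $O(h^{1/2}|\log h|)$ when both do.

The main tool is a non-linear mollifier which acts on the scale of the grid
and compares second differences of different step sizes with no truncation
error.
\end{abstract}

\maketitle

\section{Introduction}
\label{Sec:intro}

This paper is about the rate of convergence of monotone finite difference
methods (FDMs) for the obstacle problem
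\begin{align}
\label{E}
\min\{F(x,u,Du,D^2u),u-g\}=0\quad\text{in}\quad\R^N,
\end{align}
where
\begin{equation}
\label{defF}
\begin{split}
F(x,r,p,X)=\lambda r&+\sup_{\alp\in\A}
\big\{-\tr[a^\alp(x)X]+H^\alp(x,r,p)\big\}\\
&+\inf_{\beta\in\B}\big\{-\tr[a^\beta(x)X]+H^\beta(x,r,p)\big\}.
\end{split}
\end{equation}
Here $\A$ and $\B$ are arbitrary non-empty disjoint sets and $\lambda>0$.
The matrices $a^\alp,a^\beta\geq0$ may degenerate, and the Hamiltonians
$H^\alp,H^\beta$ need not be convex or concave in any variable. The
equation $F=0$ is included by taking $g$ very negative. Problem \eqref{E}
covers the Isaacs equations \cite{FS} of zero-sum games in which each player
controls a separate source of noise, and viscous Hamilton--Jacobi equations
with non-convex Hamiltonians. Its solutions are understood in the viscosity
sense \cite{CIL}, and in general they are no better than Lipschitz.

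For first order equations, Crandall and Lions \cite{CL} obtained the rate
$h^{1/2}$ without any convexity. For second order equations the theory began
with Krylov \cite{Kr1,Kr2} and Barles and Jakobsen \cite{BJ1,BJ2}, and it
needs $F$ to be convex in $(r,p,X)$. In that case FDMs converge at the rate
$h^{1/2}$ \cite{Kr3}, which is optimal.

Much less is known without convexity. Jakobsen treated one space dimension in
\cite{J1}. In \cite{J2}, which is our starting point, he considered
\eqref{E} when the infimum in \eqref{defF} is absent and $H^\alp$ is affine
in $p$. For FDMs with $a^\alp$ independent of $x$ he found the rate
$h^{1/6}$, and $h^{1/4}$ for semiconvex $g$. Obstacle problems with variable
diffusion were studied by Bonnans, Maroso, and Zidani \cite{BMZ}. For
uniformly elliptic equations, Caffarelli and Souganidis \cite{CS}, Turanova
\cite{T}, and Krylov \cite{Kr4} obtained algebraic rates with unspecified
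exponents. Non-local Isaacs equations of order less than two are treated in
\cite{BCJ}. Recently Guo, Tran, and Zhang \cite{GTZ} considered time dependent
equations with a linear diffusion and a non-convex Hamiltonian. Their
exponents are close to $1/2$ for non-degenerate diffusions and close to $1/8$
for degenerate ones.

We use the standard schemes with a fixed stencil $e_1,\dots,e_K\in\R^N$, see
\cite{KD,BZ,Kr3}. Put
\begin{gather*}
\Delta_{h,k}\phi(x)=\frac{\phi(x+he_k)-2\phi(x)+\phi(x-he_k)}{h^2},\\
D_h\phi(x)=\Big(\frac{\phi(x\pm he_k)-\phi(x)}h\Big)_{k,\pm}\in\R^{2K}.
\end{gather*}
For $\gamma\in\A\cup\B$, let $a^\gamma=\sum_k(\sigma_k^\gamma)^2e_k\otimes e_k$
and let $\hat H^\gamma$ be a monotone numerical Hamiltonian for $H^\gamma$.
The scheme is
\begin{align}
\label{S}
\min\{F_h[u_h],u_h-g\}=0\quad\text{in}\quad\R^N,
\end{align}
where
\begin{align*}
F_h[\phi]=\lambda\phi&+\sup_{\alp}\Big\{-\sum_k\sigma_k^\alp(x)^2
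\Delta_{h,k}\phi+\hat H^\alp(x,\phi,D_h\phi)\Big\}\\
&+\inf_{\beta}\Big\{-\sum_k\sigma_k^\beta(x)^2
\Delta_{h,k}\phi+\hat H^\beta(x,\phi,D_h\phi)\Big\}.
\end{align*}
If the $e_k$ are integer vectors, then \eqref{S} can be restricted to the
grid $h\Z^N$.

As an illustration, take bounded Lipschitz $\sigma$ and $f$, a large $\lambda$,
and the equation
$$\lambda u-\min\{\sigma(x)^2u_{x_1x_1},u_{x_2x_2}\}
-\max\{u_{x_1x_1},u_{x_3x_3}\}+|u_{x_1}|-|u_{x_2}|=f(x)$$
in $\R^3$. Use central differences for the second derivatives and the
Lax--Friedrichs method for the first derivatives. Theorem \ref{ThmTwo} gives
$$\|u-u_h\|_{L^\infty}\leq Ch^{1/2}|\log h|.$$
If the term with the maximum is removed, Theorem \ref{ThmOne} gives
$$\|u-u_h\|_{L^\infty}\leq Ch^{1/2}.$$
The first bound holds for every problem \eqref{E}--\eqref{defF} with Lipschitz
data and solution, and the second holds whenever $a^\beta\equiv0$. The
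exponent $1/2$ cannot be improved (Proposition \ref{Sharp}). We do not know
whether the logarithm is needed. We do not treat general Isaacs equations, in
which the choices of diffusion of the two players are coupled.

We now describe the method. In Krylov's approach one mollifies a subsolution.
To control the truncation error, the mollifier must have width $h^{1/2}$. On
that scale the gradient can vary by an amount of order one, which is why
convexity in $p$ is needed. We construct instead a \emph{non-linear}
mollifier $R$ of mean width $h$ which produces no truncation error at all. It
is a convolution with a heavy-tailed kernel, plus a sum of maximal functions
of Littlewood--Paley pieces. On the scale $h$, the gradient and the
coefficients can be frozen at the cost $h^{1/2}$. This proves Theorem
\ref{ThmOne}.

When both players control the diffusion, averaging destroys both sub- and
supersolutions. We then compare the scheme with a game in which the players
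move in turn, each for a time $h$. Each turn is a convex or concave problem,
so $R$ applies to it. Exchanging the order of the players amounts to a shift
by one turn, an observation that is classical for differential games with
separated dynamics, cf.\ \cite{Fr}. The difficulty is that variable
coefficients cannot be frozen directly for so long a time. We do this in
dyadic stages, using a continuous dependence estimate for difference schemes
(Lemma \ref{CD}). The number of stages accounts for the logarithm.

We write $|\phi|_0$ for the supremum norm, $[\phi]_\nu$ for the H\"older
seminorm of order $\nu\in(0,1]$, and $|\phi|_\nu=|\phi|_0+[\phi]_\nu$. The
space of bounded continuous functions is $C_b$. Constants denoted by $C$ may
change from line to line. They never depend on step sizes or regularization
parameters.

The mollifier is constructed in Section \ref{Sec:Reg}. Section \ref{Sec:Pre}
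contains the assumptions and some auxiliary results, and Section
\ref{Sec:Main} the error bounds. Section \ref{Sec:App} gives examples and the
lower bound. Estimates for schemes with frozen coefficients are proved in the
Appendix.

\section{The regularization method}
\label{Sec:Reg}

The result of this section involves only the stencil and not the equation.

\begin{theorem}
\label{Reg}
For every $h>0$ there is an operator $R:C_b(\R^N)\to C_b(\R^N)$ with the
following property. For each $\phi\in C_b$ and $x\in\R^N$ there is a
probability measure $\mu$ on $\R^N$ such that:
\begin{itemize}
\item[(R1)] $\int z\,d\mu=0$ and $\mu(|z|>r)\leq Ch^2/r^2$ for all $r>0$,
where $C$ depends only on the stencil.
\item[(R2)] $R\psi(y)\geq\int\psi(y+z)\,d\mu(z)$ for all $\psi\in C_b$ and
$y\in\R^N$, with equality when $(\psi,y)=(\phi,x)$.
\item[(R3)] $\Delta_{s,k}R\phi(x)\geq\int\Delta_{s',k}\phi(x+z)\,d\mu(z)$ for
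all $k$ and all $s,s'\in(0,2h]$.
\end{itemize}
\end{theorem}

By (R2), $R$ is a supremum of convolutions with probability measures. So it
preserves order, and it commutes with translations and with the addition of
constants. By (R1),
\begin{align}
\label{mom}
\int|z|\,d\mu\leq Ch,\qquad
\int\min\{|z|^2,|z|\}\,d\mu\leq Ch^2|\log h|\quad(h\leq1/2).
\end{align}

\begin{remark}
No convolution has these properties. For a convolution, (R3) applied to
$\pm\phi$ would be an identity, and this is impossible since the symbols of
$\Delta_{s,k}$ and $\Delta_{s',k}$ differ near the origin.
\end{remark}

\subsection*{The proof of Theorem \ref{Reg}}

We first work on $\R$ and write $\Delta_s$ for the second difference quotient.
For $\Lambda\geq16$ let
$$\chi(t)=(1+t^2/\Lambda^2)^{-2},\qquad
\M f(x)=\max_{t\in\R}\chi(t)|f(x+t)|.$$
This is a maximal function of the type introduced by Peetre \cite{P}. If $f$
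oscillates with frequency close to one, then $|f|$ is strongly concave at its
peaks, while $\M f$ is almost convex. The next lemma measures this gain.

\begin{lemma}
\label{band}
There are $q>1$, $\Lambda\geq16$, and $s_1\in(0,1]$ such that the following
holds. Let $f$ be bounded, with spectrum in $\{1/q\leq|\xi|\leq q\}$, and let
$\M f(x)=\iota\chi(t)f(x+t)$ with $\iota=\pm1$. Then for $s,s'\in(0,s_1]$,
\begin{align}
\label{b1}
|\Delta_sf(x)-\Delta_{s'}f(x)|&\leq C\max\{s,s'\}^2\M f(x),\\
\label{b2}
\Delta_s\M f(x)&\geq\iota\chi(t)\Delta_{s'}f(x+t)+\tfrac14\M f(x).
\end{align}
\end{lemma}

\begin{proof}
Since $\chi(t)\leq(1+|t-t'|/\Lambda)^4\chi(t')$, every kernel $k$ satisfies
\begin{align}
\label{b3}
\M(k*f)\leq\M f\int|k(y)|(1+|y|/\Lambda)^4dy.
\end{align}
Take $\eta\in C_c^\infty(-3,3)$ with $\eta=1$ on $[-2,2]$, and $q<4/3$. Then
$f''+f=k*f$, where
$$\hat k(\xi)=(1-\xi^2)\,\eta\Big(\frac{|\xi|-1}{q-1}\Big).$$
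After an affine change of variable, each of the two bumps of $\hat k$ is $q-1$
times a function from a bounded subset of $C_c^\infty$. Hence
$\|k\|_{L^1}\leq C(q-1)$. Fix $q$ so that $\|k\|_{L^1}\leq1/8$, and then
$\Lambda$ so large that \eqref{b3} gives $\M(f''+f)\leq\frac14\M f$.

The derivative $f^{(4)}$ is the convolution of $f$ with a fixed Schwartz
function. Taylor's formula and \eqref{b3} therefore give
$\M(\Delta_sf-f'')\leq Cs^2\M f$ for $s\leq1$. This proves \eqref{b1}. For
small $s_1$ it also gives
$$\iota\chi(t)\Delta_{s'}f(x+t)\leq\big(-1+\tfrac14+Cs_1^2\big)\M f(x)
\leq-\tfrac12\M f(x).$$
On the other hand, $\M f(x\pm s)\geq\chi(t\mp s)|f(x+t)|$ and
$\chi''\geq-4\Lambda^{-2}\chi$. Thus
$$\Delta_s\M f(x)\geq|f(x+t)|\,\Delta_s\chi(t)
\geq-64\Lambda^{-2}\M f(x)\geq-\tfrac14\M f(x),$$
and \eqref{b2} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Reg}]
1) \emph{The operator on $\R$.} Let $\omega(t)=(1+|t|)^{-3}$. Then
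$\int\omega=1$ and $\omega*\omega\leq C\omega$. Let $\rho_0\geq0$ be an even
Schwartz function with integral one and spectrum in $(-1,1)$, and put
$\rho=\rho_0*\omega$. Then
$$\rho\leq C\omega,\qquad\rho*\omega\leq C\rho.$$
Take an even $\varphi\in C_c^\infty(-q,q)$ with $\varphi=1$ on $[-1,1]$, and
define $\psi_j$ by $\hat\psi_j(\xi)=\varphi(q^j\xi)-\varphi(q^{j+1}\xi)$. For
$f\in C_b(\R)$ and a small $\theta>0$ put
\begin{gather*}
f_j=\psi_j*\rho*f,\qquad\M_jf(x)=\max_t\chi(q^{-j}t)|f_j(x+t)|,\\
R_0f=\rho*f+\theta\sum_{j\geq0}q^{-2j}\M_jf.
\end{gather*}
Then $R_0f(x)$ is the maximum of $\int f(x+y)n(y)\,dy$ over all kernels
$$n=\rho+\theta\rho*k,\qquad
k(y)=\sum_{j\geq0}q^{-2j}\iota_j\chi(q^{-j}t_j)\psi_j(y-t_j),$$
where $t_j\in\R$ and $\iota_j=\pm1$. For any such choice, the series for $k$
is dominated by
$$C\sum_jq^{-3j}(1+q^{-j}|y|)^{-4}\leq C\omega(y).$$
We can therefore fix $\theta$ so that always $0\leq n\leq2\rho$. Since
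$\int\psi_j=\int y\psi_j=0$, every $n$ is a probability density with mean
zero.

2) \emph{The second differences.} Let $n$ be a maximizing kernel at $x$, and
let $s,s'\leq s_0\leq s_1$. The second derivative of $\rho*f-\sum_{j<J}f_j$
tends uniformly to zero as $J\to\infty$. So Lemma \ref{band}, applied to each
$f_j(q^j\cdot)$, gives
\begin{align*}
&\Delta_sR_0f(x)-\int\Delta_{s'}f(x+y)n(y)\,dy\\
&=\sum_j(\Delta_s-\Delta_{s'})f_j(x)
+\theta\sum_jq^{-2j}\big[\Delta_s\M_jf(x)
-\iota_j\chi(q^{-j}t_j)\Delta_{s'}f_j(x+t_j)\big]\\
&\geq\big(\theta/4-Cs_0^2\big)\sum_jq^{-4j}\M_jf(x).
\end{align*}
We fix $s_0$ so small that this is non-negative.

3) \emph{The operator on $\R^N$.} Let $l=2h/s_0$ and
$$R_k\phi(x)=R_0[t\mapsto\phi(x+tle_k)](0),\qquad R=R_1R_2\cdots R_K.$$
Since $0\leq n\leq2\rho$, dominated convergence shows that $R_k$ maps $C_b$
into $C_b$. Put $\phi_{K+1}=\phi$ and $\phi_k=R_k\phi_{k+1}$. Let $n_{k,x}$ be
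a maximizing kernel for $R_k\phi_{k+1}(x)$. It depends measurably on $x$ if we
take each maximizer $t_j$ of least modulus, with ties resolved in favour of
the positive sign. Define the Markov operators
$$P_k\psi(x)=\int\psi(x+tle_k)\,n_{k,x}(t)\,dt.$$
Then $\phi_k=P_k\phi_{k+1}$, and $R_k\psi(\cdot+\xi)\geq P_k[\psi(\cdot+\xi)]$
for all $\psi$ and $\xi$. Hence
$$\Delta_{s,i}\phi_k\geq P_k\Delta_{s,i}\phi_{k+1}\quad\text{for all }i,s.$$
By step 2) we also have
$\Delta_{s,k}\phi_k\geq P_k\Delta_{s',k}\phi_{k+1}$ for $s,s'\leq2h$.

Define $\mu$ by $\int\psi(x+z)\,d\mu=P_1\cdots P_K\psi(x)$. Composing the
above relations gives (R2) and (R3). Finally, $\mu$ is the law of
$l\sum_k\tau_ke_k$, where each $\tau_k$, given the previous ones, has mean
zero and a density bounded by $C\omega$. This gives (R1).
\end{proof}

\section{Finite Difference Schemes -- Preliminaries}
\label{Sec:Pre}

We assume that $e_1,\dots,e_N$ is the standard basis of $\R^N$, and that there
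is a constant $L$ such that the following hold for all
$\gamma\in\A\cup\B$.\medskip

\noindent{\bf (A1)} $a^\gamma=\sum_{k=1}^K(\sigma_k^\gamma)^2e_k\otimes e_k$,
where $\sigma_k^\gamma\geq0$ and $|\sigma_k^\gamma|_1\leq L$.\medskip

\noindent{\bf (A2)} $\lambda>0$, $|g|_1\leq L$, and
$|H^\gamma(\cdot,0,0)|_0\leq L$. The function $H^\gamma$ is non-decreasing in
$r$, and
$$|H^\gamma(x,r,p)-H^\gamma(x',r',p')|\leq
L\big((1+|r|+|p|)|x-x'|+|r-r'|+|p-p'|\big).$$

The numerical Hamiltonians $\hat H^\gamma(x,r,\xi)$, $\xi\in\R^{2K}$, are as
in \cite{CL}:\medskip

\noindent{\bf (S1)} (Monotonicity) $\hat H^\gamma$ is non-decreasing in $r$
and non-increasing in each component of $\xi$.\medskip

\noindent{\bf (S2)} (Regularity) $\hat H^\gamma$ satisfies the inequality in
(A2), with $\xi$ in place of $p$.\medskip

\noindent{\bf (S3)} (Consistency)
$\hat H^\gamma\big(x,r,(\pm p\cdot e_k)_{k,\pm}\big)=H^\gamma(x,r,p)$.\medskip

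These assumptions are in force in the rest of the paper. The first lemma is
standard.

\begin{lemma}
\label{WP}
Problem \eqref{E} has a unique viscosity solution $u\in C_b$, and \eqref{S}
has a unique solution $u_h\in C_b$. Moreover $|u_h|_0\leq C$, and $u_h\to u$
uniformly in $\R^N$.
\end{lemma}

\begin{proof}
For $\tau>0$ small in terms of $h$, the map
$\phi\mapsto\max\{g,\phi-\tau F_h[\phi]\}$ is an order preserving contraction
of $C_b$. Its fixed point is $u_h$, and comparison with constants gives the
bound. The comparison principle for bounded sub- and supersolutions of
\eqref{E} holds by \cite{CIL}. The argument of \cite{BS} then gives $u$ and
locally uniform convergence.

Now let $h_n\to0$ and $x_n\in\R^N$. Along a subsequence, the translates of
$(F,g)$ by $x_n$ converge locally uniformly. The limit operator is strictly
increasing in $r$, is Lipschitz in $(p,X)$, and satisfies the structure
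condition \cite[(3.14)]{CIL} for bounded $r$, with the same constants as $F$.
So comparison holds for the limit problem. Both $u(x_n+\cdot)$ and
$u_{h_n}(x_n+\cdot)$ then converge locally uniformly to its solution, and
$(u-u_{h_n})(x_n)\to0$.
\end{proof}

\begin{remark}
\label{RemLip}
It is well known that $u$ is H\"older continuous, and that it is Lipschitz
when $\lambda$ is large in terms of $L$ and the stencil, see e.g.\ \cite{JK}.
We will not need any estimate on the continuity of $u_h$.
\end{remark}

We use sup- and inf-convolutions centered at a slope $p$. For $\eps>0$ let
\begin{align*}
Q^p_\eps\phi(x)&=\sup_z\Big\{\phi(x+z)-p\cdot z-\frac{|z|^2}{2\eps}\Big\},\\
Q^p_{-\eps}\phi(x)&=\inf_z\Big\{\phi(x+z)-p\cdot z+\frac{|z|^2}{2\eps}\Big\}.
\end{align*}
These operators preserve order and do not increase oscillations or Lipschitz
constants. They satisfy
\begin{gather}
\label{Q1}
Q^p_{\pm\eps}\phi=Q^0_{\pm\eps}\phi(\cdot\mp\eps p)\pm\tfrac\eps2|p|^2,\qquad
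Q^p_{\pm\eps}Q^p_{\pm\eps'}=Q^p_{\pm(\eps+\eps')},\\
\label{Q2}
Q^p_{-\eps}\leq I\leq Q^p_\eps,\qquad
Q^p_\eps Q^p_{-\eps}\leq I\leq Q^p_{-\eps}Q^p_\eps.
\end{gather}
The next lemma turns a bound on an average of a sup-convolution into a
pointwise bound on its gradient.

\begin{lemma}
\label{convex}
Let $\mu$ be a probability measure with $\int|z|\,d\mu\leq C_0h$. Let $\Psi$
be convex on $\R^N$ with at most quadratic growth, and assume that
$$\int[\Psi(z+\xi)-\Psi(z)]\,d\mu(z)\leq|\xi|^2\quad\text{for all }\xi.$$
Then every subgradient of $\Psi$ at $z$ has length at most $C(|z|+h)$, where
$C=C(C_0)$.
\end{lemma}

\begin{proof}
The ball $D=\{|z|\leq2C_0h\}$ has $\mu(D)\geq1/2$. The integral over the
complement of $D$ is convex in $\xi$ and vanishes at $\xi=0$, so it lies above
a linear function. Hence there are $b$ and $c$ such that
$\tilde\Psi(z)=\Psi(z)-b\cdot z-c$ satisfies
$$\int_D\tilde\Psi\,d\mu=0,\qquad
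\frac1{\mu(D)}\int_D\tilde\Psi(z+\xi)\,d\mu\leq2|\xi|^2.$$
Jensen's inequality gives $\tilde\Psi(z)\leq C(|z|+h)^2$. There is $z_0\in D$
with $\tilde\Psi(z_0)\geq0$, so also
$\tilde\Psi(z)\geq-\tilde\Psi(2z_0-z)\geq-C(|z|+h)^2$. By convexity, the
subgradients of $\tilde\Psi$ at $z$ are bounded by $C(|z|+h)$. The hypothesis
now yields $b\cdot\xi-Ch|\xi|\leq|\xi|^2$ for all $\xi$, and so $|b|\leq Ch$.
\end{proof}

The rest of this section is needed only when both players control the
diffusion. We call an operator $G_s$ \emph{reduced} if it has the same form as
$F_s$, but the term $\lambda\phi$ is absent and the Hamiltonians do not depend
on $r$. For a reduced operator and $\zeta=(x,p)$ we freeze the coefficients
and define
\begin{align*}
A_s^\zeta\phi&=\inf_\alp\Big\{\sum_k\sigma_k^\alp(x)^2\Delta_{s,k}\phi
-H^\alp(x,p)\Big\},\\
B_s^\zeta\phi&=\sup_\beta\Big\{\sum_k\sigma_k^\beta(x)^2\Delta_{s,k}\phi
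-H^\beta(x,p)\Big\}.
\end{align*}
The letter $S$ stands for either $A$ or $B$. These operators are Lipschitz on
$C_b$, and also on the continuous functions of quadratic growth with the
natural weighted norm. We write $e^{tS}$ for the flow of
$\partial_t\phi=S\phi$. It preserves order, and it commutes with translations
and with the addition of constants. The following three lemmas are proved in
the Appendix.

\begin{lemma}
\label{flow}
For fixed $\zeta=(x,p)$ and $s$, and for $t,c\geq0$, $\eps>0$, and
$y,\bar p\in\R^N$:
\begin{itemize}
\item[(a)] $e^{tB}e^{tA}\leq e^{tA}e^{tB}$.
\item[(b)] $Q_\eps^{\bar p}e^{tS}\leq e^{tS}Q_\eps^{\bar p}$.
\item[(c)] $e^{tS}(\phi+c|\cdot-y|^2)\leq e^{tS}\phi+c|\cdot-y|^2+Cct$.
\item[(d)] $|e^{tS}\phi-\phi|_0\leq C[\phi]_1\sqrt t+Ct(1+|p|)$.
\end{itemize}
\end{lemma}

\begin{lemma}[Change of step]
\label{step}
Let $s,s'\leq h\leq1/2$ and $0<\eps\leq1$. For all $t\geq0$,
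$\bar p\in\R^N$, and $\phi\in C_b$,
$$e^{tS_s^\zeta}\phi\leq e^{tS_{s'}^\zeta}Q_\eps^{\bar p}\phi
+C\frac{h^2|\log h|}\eps,$$
where $C$ depends only on the stencil and on a bound for the oscillation of
$\phi$.
\end{lemma}

\begin{lemma}[Continuous dependence]
\label{CD}
Let $\zeta=(x,p)$, $\zeta'=(x',p')$, and $\delta=|x-x'|$. For all
$s,t,\eps>0$, $\bar p\in\R^N$, and $\phi\in C_b$,
\begin{align*}
e^{tS_s^{\zeta'}}\phi\leq e^{tS_s^\zeta}Q_\eps^{\bar p}\phi
&+Ct\big((1+\min\{|p|,|p'|\})\delta+|p-p'|\big)
+\frac C\eps\big(t\delta^2+s\sqrt t\,\delta\big).
\end{align*}
\end{lemma}

\section{Finite Difference Schemes -- The Main Results}
\label{Sec:Main}

Let $u$ and $u_h$ be the solutions of \eqref{E} and \eqref{S}. The first
result concerns operators that are convex in the Hessian only.

\begin{theorem}
\label{ThmOne}
Assume (A1), (A2), (S1) -- (S3), and $a^\beta\equiv0$ for all $\beta\in\B$. If
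$[u]_\nu<\infty$ for some $\nu\in(0,1]$, then
$$|u-u_h|_0\leq Ch^{\nu/2}\quad\text{for}\quad0<h\leq1.$$
\end{theorem}

The second result allows both players to control the diffusion.

\begin{theorem}
\label{ThmTwo}
Assume (A1), (A2), and (S1) -- (S3). If $u$ is Lipschitz, then
$$|u-u_h|_0\leq Ch^{1/2}|\log h|\quad\text{for}\quad0<h\leq1/2.$$
\end{theorem}

The constants depend only on the stencil, $L$, $\lambda$, and the regularity
of $u$. By Remark \ref{RemLip}, $u$ is automatically Lipschitz when $\lambda$
is large.

\subsection*{The proof of Theorem \ref{ThmOne}}

We add $\inf_\beta\hat H^\beta$ to every $\hat H^\alp$ and then forget $\B$.
Put
$$E=h^{\nu/2},\qquad\eps=h/E.$$
By Lemma \ref{WP} there is $h'\leq h$ with $|u_{h'}-u|_0\leq E$. Let
$(h_1,h_2)$ be $(h,h')$ or $(h',h)$, and put $w=u_{h_1}$ and $v=u_{h_2}$. It
suffices to prove that $w-v\leq CE$ in both cases.

1) \emph{Doubling of variables.} Let $W=Q_\eps^0w$. Since
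$[W]_1\leq C/\sqrt\eps$, (R2) and \eqref{mom} give $|RW-W|_0\leq CE$. For
$0<\eta\leq E$, let $(\bx,\by)$ be a maximum point of
$$\Phi(x,y)=RW(x)-v(y)-\frac{|x-y|^2}{2\eps}-\eta\sqrt{1+|y|^2},$$
and put
$$p=\frac{\bx-\by}\eps,\qquad\hx=\bx+\eps p,\qquad r=RW(\bx).$$
We will prove that
\begin{align}
\label{goal}
r-v(\by)\leq CE.
\end{align}
Since $w\leq W$ and $\Phi(x,x)\leq r-v(\by)$, the theorem then follows by
letting $\eta\to0$. We may assume that $r\geq v(\by)$.

One of the functions $RW$ and $v$ has increments bounded by
$[u]_\nu|x-y|^\nu+2E$. Compare $\Phi(\bx,\by)$ with $\Phi(\by,\by)$ in the
first case and with $\Phi(\bx,\bx)$ in the second. For $d=|\bx-\by|\leq C$ we
get $d^2/\eps\leq C(d^\nu+E)$, and so
\begin{align}
\label{near}
|\bx-\by|=|\hx-\bx|\leq C\sqrt h,\qquad(1+|p|)\sqrt h\leq CE.
\end{align}

2) \emph{The gradient of $W$ near $\bx$.} Let $\mu$ be the measure given by
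Theorem \ref{Reg} for $(W,\bx)$. By (R2) and the maximality of $(\bx,\by)$,
$$\int[W(\bx+z+\xi)-W(\bx+z)]\,d\mu\leq RW(\bx+\xi)-RW(\bx)
\leq p\cdot\xi+\frac{|\xi|^2}{2\eps}.$$
As $\mu$ has mean zero, Lemma \ref{convex} applies to the convex function
$$\Psi(z)=\eps[W(\bx+z)-p\cdot z]+|z|^2/2.$$
For each $z$ choose $Y=Y(z)$ such that
$$W(\bx+z)=w(Y)-\tfrac\eps2|P|^2,\quad\text{where}\quad
P=P(z)=(Y-\bx-z)/\eps.$$
Then $Y-\hx=\eps(P-p)+z$ is a subgradient of $\Psi$ at $z$. Hence
\begin{align}
\label{YP}
|Y-\hx|+\eps|P-p|\leq C(|z|+h).
\end{align}
For $|z|\leq\sqrt h$ it follows from \eqref{near} and \eqref{YP} that
\begin{align}
\label{wY}
w(Y)\geq W(\bx+z)\geq W(\bx)+P(0)\cdot z-\frac{|z|^2}{2\eps}\geq r-CE.
\end{align}
If $w(Y)\leq g(Y)$ for some such $z$, then \eqref{goal} holds, because
$g(Y)\leq g(\by)+C\sqrt h\leq v(\by)+CE$. So we may assume that
$F_{h_1}[w](Y)=0$ whenever $|z|\leq\sqrt h$.

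3) \emph{Freezing the coefficients.} By the definition of $W$, for all $\xi$,
$$w(Y+\xi)-w(Y)\leq\min\Big\{W(\bx+z+\xi)-W(\bx+z),\
P\cdot\xi+\frac{|\xi|^2}{2\eps}\Big\}.$$
So the components of $D_{h_1}w(Y)$ are at most $\pm P\cdot e_k+CE$, and
$$\Delta_{h_1,k}w(Y)\leq m_k:=
\min\{\Delta_{h_1,k}W(\bx+z),|e_k|^2/\eps\}.$$
Since $W$ is semiconvex, $|m_k|\leq|e_k|^2/\eps$. For $|z|\leq\sqrt h$ and
every $\alp$, the scheme and (S1) -- (S3) give
$$\sum_k\sigma_k^\alp(Y)^2m_k\geq\lambda w(Y)+H^\alp(Y,w(Y),P)-CE.$$
We replace $(Y,w(Y),P)$ by $(\hx,r,p)$ using \eqref{near}--\eqref{wY}, and
obtain
$$\sum_k\sigma_k^\alp(\hx)^2\Delta_{h_1,k}W(\bx+z)\geq
\lambda r+H^\alp(\hx,r,p)-\frac C\eps\big(h+|z|+1_{\{|z|>\sqrt h\}}\big).$$
For $|z|>\sqrt h$ this inequality holds as well, since the left hand side is
at least $-C/\eps$ and $|r|+|p|\leq C/\eps$. Now integrate with respect to
$\mu$. By (R1) and (R3), for any $s_1,\dots,s_K\in(0,2h]$,
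\begin{align}
\label{sub}
\sum_k\sigma_k^\alp(\hx)^2\Delta_{s_k,k}RW(\bx)\geq
\lambda r+H^\alp(\hx,r,p)-CE.
\end{align}

4) \emph{The scheme for $v$.} Fix $\alp$ and $k$, and write
$\sigma=\sigma_k^\alp(\hx)$ and $\sigma'=\sigma_k^\alp(\by)$. We claim that
$s_k$ can be chosen so that
\begin{align}
\label{couple}
\sigma^2\Delta_{s_k,k}RW(\bx)-\sigma'^2\Delta_{h_2,k}v(\by)
\leq C\frac{(\sigma-\sigma')^2}\eps+C\eta\leq CE.
\end{align}
If $0<\sigma\leq2\sigma'$, take $s_k=h_2\sigma/\sigma'$. Add the two
inequalities $\Phi(\bx\pm s_ke_k,\by\pm h_2e_k)\leq\Phi(\bx,\by)$ and multiply
by $\sigma'^2/h_2^2$. Otherwise $\sigma^2+\sigma'^2\leq5(\sigma-\sigma')^2$.
Then any $s_k$ will do, because maximality gives
$\Delta_{s_k,k}RW(\bx)\leq C/\eps$ and $\Delta_{h_2,k}v(\by)\geq-C/\eps$. The
last inequality in \eqref{couple} follows from \eqref{near}.

Maximality in $y$ also shows that the components of $D_{h_2}v(\by)$ are at
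least $\pm p\cdot e_k-CE$. By (S1) -- (S3) and \eqref{near},
$$\hat H^\alp(\by,v(\by),D_{h_2}v(\by))\leq H^\alp(\hx,r,p)+CE.$$
Combine this with \eqref{sub} and \eqref{couple}, and take the supremum over
$\alp$. We find
$$0\leq F_{h_2}[v](\by)\leq\lambda(v(\by)-r)+CE,$$
which is \eqref{goal}.\qed

\subsection*{The proof of Theorem \ref{ThmTwo}}

Since $u$ and $u_h$ are bounded, we may assume that $h$ is small. Put
$$\eps=C_*\sqrt h\,|\log h|,$$
where $C_*\geq1$ is an absolute constant fixed below. We first show that a
subsolution of a reduced scheme is almost a subsolution of a frozen game in
which the players move in turn.

\begin{lemma}
\label{split}
Let $s\leq h$, let $G_s$ be reduced, and let $g_1$ be bounded and Lipschitz.
Let $w\in C_b$ satisfy $G_s[w]\leq0$ on $\{w>g_1\}$. If $h$ is small, then for
all $\zeta=(x,p)$ with $|p|\leq1/\eps$,
$$w(x)\leq e^{hA_s^\zeta}e^{hB_s^\zeta}Q_\eps^p
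\big[\max\{w,g_1+\Gamma\sqrt h\}\big](x)+Ch\eps(1+|p|).$$
The constants $\Gamma$ and $C$ and the threshold for $h$ depend only on the
stencil, $L$, $|w|_0$, and $[g_1]_1$.
\end{lemma}

\begin{proof}
Write $T_t^\zeta=e^{tA_s^\zeta}e^{tB_s^\zeta}$. Let $n$ be the least integer
with $2^{-n}h\leq s^5$, and put
$$t_j=2^{j-n}h,\qquad\eps_0=\sqrt s,\qquad
\eps_{j+1}=\eps_j+2(\sqrt{t_j}+\sqrt s).$$
Then $\eps_j\geq\sqrt{t_j}$ and $\eps_n\leq C(\sqrt h+\sqrt s\,|\log s|)$. We
fix $C_*$ so that $\eps_n\leq\eps$. Let
$w_j=\max\{w,g_1+\Gamma\sqrt{t_j}\}$. We prove by induction on $j\leq n$ that
\begin{align}
\label{Pj}
w(x)\leq T_{t_j}^{(x,p)}Q_{\eps_j}^pw_j(x)+C_0t_j\eps_j(1+|p|)
\quad\text{for all $x$ and }|p|\leq1/\eps_j.
\end{align}
The case $j=n$ gives the lemma. By Lemma \ref{flow}(d) we can fix $\Gamma$ so
that
\begin{align}
\label{obst}
T_{t_j}^{(x,p)}\phi\geq\phi-(\sqrt2-1)\Gamma\sqrt{t_j}
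\quad\text{if }[\phi]_1\leq[g_1]_1\text{ and }|p|\leq1/\eps_j.
\end{align}

1) \emph{The case $j=0$.} If $w(x)\leq g_1(x)$, then \eqref{Pj} follows from
\eqref{obst}. Otherwise put $\phi=Q_{\eps_0}^pw$ and $d=\phi(x)-w(x)\geq0$.
Since $w\leq\phi$, we have
$\Delta_{s,k}w(x)\leq\Delta_{s,k}\phi(x)+2d/s^2$. By the definition of
$\phi(x)$, the components of $D_sw(x)$ are at most
$\pm p\cdot e_k+d/s+C\sqrt s$. Thus, with $\zeta=(x,p)$,
$$0\geq G_s[w](x)\geq-(A_s^\zeta+B_s^\zeta)\phi(x)-Cd/s^2-C\sqrt s.$$
Multiply by $t_0$ and use $t_0\leq s^5$ and
$$T_{t_0}^\zeta\phi=\phi+t_0(A_s^\zeta+B_s^\zeta)\phi+O(t_0^2s^{-4}).$$
For small $h$ this gives $T_{t_0}^\zeta\phi(x)\geq\phi(x)-d-Ct_0\sqrt s$, and
\eqref{Pj} follows.

2) \emph{The induction step.} Fix $\zeta=(x,p)$ with $|p|\leq1/\eps_{j+1}$,
and write
$$t=t_j,\qquad\varrho=\sqrt t+\sqrt s,\qquad\eps'=\eps_j+\varrho.$$
Given $y$, let $z$ be a maximizer in the definition of $Q_{\eps_j}^pw(y)$, and
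put
$$p'=p+z/\eps',\qquad\zeta'=(y+z,p').$$
Since $w$ is bounded, $|p+z/\eps_j|\leq C/\sqrt{\eps_j}\leq1/\eps_j$. The
point $p'$ lies between $p$ and $p+z/\eps_j$, so \eqref{Pj} holds at $\zeta'$.
By \eqref{Q1},
$$Q_{\eps_j}^{p'}w_j(\cdot+z)\leq Q_{\eps'}^{p'}w_j(\cdot+z)
=Q_{\eps'}^pw_j+p\cdot z+\frac{|z|^2}{2\eps'}.$$
As $\frac{|z|^2}{2\eps_j}-\frac{|z|^2}{2\eps'}\geq\frac\varrho2|p-p'|^2$, we
obtain
\begin{align}
\label{ind1}
Q_{\eps_j}^pw(y)\leq T_t^{\zeta'}Q_{\eps'}^pw_j(y)-\tfrac\varrho2|p-p'|^2
+C_0t\eps_j(1+|p'|).
\end{align}

Apply Lemma \ref{CD} to both factors of $T_t^{\zeta'}$, with parameter
$\varrho/2$ and $\bar p=p$, and use Lemma \ref{flow}(b). Here
$\delta\leq|y-x|+\eps'|p-p'|$. We also have $s,t\leq\varrho^2$ and
$(1+|p|)\eps'\leq2$. Therefore
\begin{align*}
T_t^{\zeta'}Q_{\eps'}^pw_j\leq T_t^\zeta Q_{\eps_{j+1}}^pw_j
&+C(1+|p|)\varrho(t+|y-x|^2)\\
&+Ct|p-p'|+C\varrho\eps'^2|p-p'|^2.
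\end{align*}
Insert this in \eqref{ind1}. For small $h$ we have $C_0\eps_j\leq1$ and
$C\eps'^2\leq1/4$, so the terms containing $p-p'$ add up to at most
$Ct^2/\varrho\leq Ct\varrho$. Since $y$ was arbitrary,
\begin{align}
\label{ind2}
Q_{\eps_j}^pw\leq T_t^\zeta Q_{\eps_{j+1}}^pw_{j+1}
+(1+|p|)\big[C_0t\eps_j+C\varrho(t+|\cdot-x|^2)\big],
\end{align}
where $C$ does not depend on $C_0$. By \eqref{obst},
$$Q_{\eps_j}^p(g_1+\Gamma\sqrt t)\leq
T_t^\zeta Q_{\eps_j}^p(g_1+\Gamma\sqrt{2t}).$$
Hence \eqref{ind2} holds with $w_j$ in place of $w$ on the left.

Now substitute this in \eqref{Pj} at $\zeta$ and use Lemma \ref{flow}(c). By
Lemma \ref{flow}(a), $T_t^\zeta T_t^\zeta\leq T_{2t}^\zeta$. We get
$$w(x)\leq T_{2t}^\zeta Q_{\eps_{j+1}}^pw_{j+1}(x)
+(1+|p|)(2C_0t\eps_j+Ct\varrho).$$
This gives \eqref{Pj} for $j+1$, provided that $4C_0\geq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmTwo}]
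Choose $h'\leq h$ with $|u_{h'}-u|_0\leq\eps$, and define $h_1,h_2,w,v$ as in
the proof of Theorem \ref{ThmOne}. We must show that
$M:=\sup(w-v)\leq C\eps$. We may assume that $M\geq C_1\eps$ for a large
constant $C_1$.

1) \emph{Reduction.} Put $U=u$ if $v=u_{h'}$, and $U=\max\{u-M,g\}$ otherwise.
Then $|U|_1\leq C$ and
$$U\geq g,\qquad v\geq U-\eps,\qquad w\leq U+M+\eps.$$
As in \cite{J2}, we freeze the zero order variable at a known function. Let
$G_s$ be the reduced operator obtained from $F_s$ by substituting $U(x)+M/2$
for this variable, and including $\lambda(U+M/2)$ in $\hat H^\alp$. Then
\begin{align*}
G_{h_1}[w]&\leq-\lambda M/6&&\text{on }\{w>U+2M/3\},\\
G_{h_2}[v]&\geq\lambda M/6&&\text{on }\{v<U+M/3\}.
\end{align*}
From now on $A$ and $B$ refer to $G$. Define
\begin{align*}
\hat w&=\max\{w,U+3M/4\}\leq U+M+\eps,\\
\hat v&=\min\{v,U+M/4\}\geq U-\eps.
\end{align*}
Since $M/12\geq\Gamma\sqrt h$, Lemma \ref{split} applied to
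$G_{h_1}+\lambda M/6$ gives
\begin{align}
\label{wsplit}
w(x)\leq e^{hA_{h_1}^\zeta}e^{hB_{h_1}^\zeta}Q_\eps^p\hat w(x)
-\lambda hM/6+Ch\eps(1+|p|)
\end{align}
for all $\zeta=(x,p)$ with $|p|\leq1/\eps$.

2) \emph{Two comparison functions.} With $p=(x-y)/(4\eps)$, let
\begin{align*}
\Phi_A(x,y)&=\hat w(x)-e^{hA_{h_2}^{(x,p)}}Q_{-2\eps}^0\hat v(y)-2\eps|p|^2,\\
\Phi_B(x,y)&=e^{hB_{h_1}^{(y,p)}}Q_{2\eps}^0\hat w(x)-\hat v(y)-2\eps|p|^2,
\end{align*}
and let $m_A$ and $m_B$ be their suprema. By Lemma \ref{flow}(d) and the
Lipschitz continuity of $U$,
\begin{align}
\label{upper}
\Phi_A(x,y)\leq\hat w(x)-U(x)+C\eps(1+|p|)-2\eps|p|^2.
\end{align}
So $m_A$ is finite, and the same is true for $m_B$. If $v=u_{h'}$, then
$\hat v\leq u+\eps$, and Lemma \ref{flow}(d) gives
$\Phi_A(x,x)\geq w(x)-v(x)-C\eps$. If $w=u_{h'}$, the same holds for $\Phi_B$.
Thus $\max\{m_A,m_B\}\geq M-C\eps$.

The obstacle $g$ will play no further role, and what remains is symmetric.
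Indeed, replace $(w,v,U,h_1,h_2)$ by $(-v,-w,-U-M,h_2,h_1)$ and $G_s[\phi]$ by
$-G_s[-\phi]$. This exchanges $\A$ with $\B$, and $\Phi_A(x,y)$ with
$\Phi_B(y,x)$. So we may assume that
$$m_A\geq m_B,\qquad m_A\geq M-C\eps.$$
Choose $(\bx,\by)$ with $\Phi_A(\bx,\by)\geq m_A-h\eps$, and put
$p=(\bx-\by)/(4\eps)$ and $\zeta=(\bx,p)$. By \eqref{upper}, $|p|\leq C$ and
$\hat w(\bx)\geq U(\bx)+M-C\eps$. For large $C_1$ this implies
$\hat w(\bx)=w(\bx)$.

3) \emph{The turn of $B$.} Let
$V=\hat v(\cdot-6\eps p)+3\eps|p|^2$. By \eqref{Q1},
\begin{align}
\label{PhiA}
\Phi_A(\bx,\by)=w(\bx)-e^{hA_{h_2}^\zeta}Q_{-2\eps}^pV(\bx).
\end{align}
For arbitrary $z$ and $\xi$, the inequality
$\Phi_B(z-2\eps p,z+\xi-6\eps p)\leq m_B$ can be written as
$$e^{hB_{h_1}^{\zeta'}}Q_{2\eps}^p\hat w(z)\leq
m_B+V(z+\xi)-p\cdot\xi+\frac{|\xi|^2}{8\eps},$$
where $\zeta'=\big(z+\xi-6\eps p,\ p-\xi/(4\eps)\big)$. Apply Lemma \ref{CD}
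with $\delta\leq|z-\bx|+|\xi|+C\eps$. Since $h\leq\eps^2$ and $h$ is small,
\begin{align*}
e^{hB_{h_1}^\zeta}Q_\eps^p\hat w-e^{hB_{h_1}^{\zeta'}}Q_{2\eps}^p\hat w
&\leq Ch\Big(\eps+\frac{\delta^2+|\xi|}\eps\Big)\\
&\leq Ch\Big(\eps+\frac{|z-\bx|^2}\eps\Big)+\frac{|\xi|^2}{24\eps}.
\end{align*}
We add these inequalities and take the infimum over $\xi$. Since
$\frac18+\frac1{24}=\frac16$,
\begin{align}
\label{turnB}
e^{hB_{h_1}^\zeta}Q_\eps^p\hat w\leq
m_B+Q_{-3\eps}^pV+Ch\Big(\eps+\frac{|\cdot-\bx|^2}\eps\Big).
\end{align}

4) \emph{The turn of $A$.} Insert \eqref{turnB} in \eqref{wsplit} and use
Lemma \ref{flow}(c):
$$w(\bx)\leq m_B+e^{hA_{h_1}^\zeta}Q_{-3\eps}^pV(\bx)-\lambda hM/6+Ch\eps.$$
By Lemma \ref{step}, \eqref{Q1}, \eqref{Q2}, and $h|\log h|\leq\eps^2$,
$$e^{hA_{h_1}^\zeta}Q_{-3\eps}^pV\leq e^{hA_{h_2}^\zeta}Q_{-2\eps}^pV+Ch\eps.$$
In view of \eqref{PhiA} we conclude that
$m_A\leq m_B-\lambda hM/6+Ch\eps$. Since $m_A\geq m_B$, it follows that
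$M\leq C\eps$.
\end{proof}

\section{Applications}
\label{Sec:App}

\subsection{Kushner's scheme for stochastic differential games}

Let
$$H^\gamma(x,r,p)=b^\gamma(x)\cdot p+f^\gamma(x,r)$$
satisfy (A2), and let the matrices $a^\gamma$ be diagonally dominant. With
$c^\pm=\max\{\pm c,0\}$,
\begin{align}
\label{dd}
a^\gamma=\sum_{i\leq N}\Big(a_{ii}^\gamma-\sum_{j\neq i}|a_{ij}^\gamma|\Big)
e_i\otimes e_i+\sum_{i<j\leq N}\sum_\pm(a_{ij}^\gamma)^\pm
(e_i\pm e_j)\otimes(e_i\pm e_j).
\end{align}
Kushner's scheme \cite{KD} is \eqref{S} with this decomposition and the upwind
Hamiltonians
$$\hat H^\gamma(x,r,\xi)=f^\gamma(x,r)-\sum_{i\leq N}
\big(b_i^\gamma(x)^-\xi_{i,+}+b_i^\gamma(x)^+\xi_{i,-}\big).$$
Conditions (S1) -- (S3) hold, so Theorems \ref{ThmOne} and \ref{ThmTwo} give:

\begin{proposition}
Assume that the square roots of the weights in \eqref{dd} are bounded and
Lipschitz, uniformly in $\gamma$, and that $u$ is Lipschitz. Then Kushner's
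scheme satisfies $|u-u_h|_0\leq Ch^{1/2}|\log h|$ for $h\leq1/2$. If
$a^\beta\equiv0$, then $|u-u_h|_0\leq Ch^{1/2}$.
\end{proposition}

The second bound contains the finite difference result of \cite{J2}, with
$1/2$ in place of $1/6$ and $1/4$.

\subsection{Viscous Hamilton--Jacobi equations}

Consider
$$\lambda u-\tr[a(x)D^2u]+H(x,u,Du)=0\quad\text{in}\quad\R^N,$$
where $a$ satisfies (A1) and $H$ satisfies (A2). The Lax--Friedrichs
Hamiltonian
$$\hat H(x,r,\xi)=H\Big(x,r,\tfrac12(\xi_{i,+}-\xi_{i,-})_{i\leq N}\Big)
-\frac L2\sum_{i\leq N}(\xi_{i,+}+\xi_{i,-})$$
satisfies (S1) -- (S3) with a larger constant. Theorem \ref{ThmOne} gives:

\begin{proposition}
If $u$ is Lipschitz, then $|u-u_h|_0\leq Ch^{1/2}$ for $h\leq1$.
\end{proposition}

So the bound of Crandall and Lions survives the addition of a degenerate
diffusion.

\subsection{Optimality of the exponent}

For completeness we recall the familiar effect of numerical diffusion.

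\begin{proposition}
\label{Sharp}
Let $N\geq2$ and $f(t)=\min\{|t|,1\}$. The upwind scheme for
$$u-u_{x_1}-u_{x_2}=f(x_1-x_2)$$
satisfies $\liminf_{h\to0}h^{-1/2}|u-u_h|_0>0$.
\end{proposition}

\begin{proof}
The solution is $u=f(x_1-x_2)$, so $u(0)=0$. If $\Pi^1$ and $\Pi^2$ are
independent Poisson processes of rate one, then
$$u_h(0)=\int_0^\infty e^{-t}\,\EE f\big(h(\Pi_{t/h}^1-\Pi_{t/h}^2)\big)\,dt.$$
The variable $\sqrt h\,(\Pi_{t/h}^1-\Pi_{t/h}^2)$ converges in law to a
centered Gaussian with variance $2t$. Now use Fatou's lemma.
\end{proof}

The example remains valid if we add controlled diffusions that act only on
$x_3,\dots,x_N$, since neither $u$ nor $u_h$ depends on these variables.

\appendix
\section{Estimates on schemes with frozen coefficients}

We use the following form of comparison. Let $\psi:[0,T]\to C_b$ be Lipschitz,
and assume that $\partial_t\psi\leq S\psi+c$ at every point of $\R^N$ for
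almost every $t$. Then $\psi(t)\leq e^{tS}\psi(0)+ct$. This follows from
Gronwall's inequality, because $S+\Lambda I$ is Lipschitz and order preserving
for large $\Lambda$.

It suffices to prove Lemmas \ref{step} and \ref{CD} for $S=A$. Indeed,
$\phi\mapsto-B(-\phi)$ is an operator of type $A$. Apply the result for this
operator to $-Q_\eps^{\bar p}\phi$, with slope $-\bar p$ and with the roles of
the two flows exchanged. Then use
$Q_{-\eps}^{\bar p}Q_\eps^{\bar p}\phi\geq\phi$.

\begin{proof}[Proof of Lemma \ref{flow}]
We have $e^{tS}=\lim_n(I+\tau S)^n$, where $\tau=t/n$. For small $\tau$,
$$I+\tau A=\inf_\alp P^\alp,\qquad I+\tau B=\sup_\beta P^\beta,$$
where each $P^\gamma$ is a convolution with a probability measure followed by
the addition of a constant. These maps preserve order and commute. Hence
$$(I+\tau B)(I+\tau A)\leq\sup_\beta\inf_\alp P^\beta P^\alp
\leq\inf_\alp\sup_\beta P^\alp P^\beta\leq(I+\tau A)(I+\tau B),$$
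and repeated use of this inequality gives (a).

Part (b) holds because $e^{tS}$ preserves order and commutes with translations
and constants. Part (c) follows from $S(\phi+c|\cdot-y|^2)\leq S\phi+Cc$. For
(d), note that
$$|\phi-\phi(y)|\leq[\phi]_1\big(\sqrt t+|\cdot-y|^2/\sqrt t\big),
\qquad|S0|\leq C(1+|p|),$$
and apply (c) to $S$ and to $-S(-\,\cdot)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{step}]
We omit $\zeta$. Let $\phi_t=e^{tA_s}\phi$, and let $\mu$ be the measure given
by Theorem \ref{Reg} for $(\phi_t,y)$. If $t\mapsto R\phi_t(y)$ is
differentiable at $t>0$, then (R2) and (R3) give
$$\partial_tR\phi_t(y)=\int A_s\phi_t(y+z)\,d\mu\leq A_{s'}R\phi_t(y).$$
By comparison,
\begin{align}
\label{inter}
Re^{tA_s}\leq e^{tA_{s'}}R.
\end{align}

Suppose that $f$ has oscillation at most $C$ and that $f+|\cdot|^2/\eps$ is
convex. A subgradient $b$ of $f$ at $y$ satisfies $|b|\leq C/\sqrt\eps$, and
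$$f(y+z)-f(y)-b\cdot z\geq-\frac C\eps\min\{|z|^2,|z|\}.$$
So (R1), (R2), and \eqref{mom} give $f\leq Rf+\kappa$, where
$\kappa=Ch^2|\log h|/\eps$. In the same way, $Rf\leq f+\kappa$ if
$f-|\cdot|^2/\eps$ is concave.

Write $Q=Q_{\eps/2}^{\bar p}$ and $Q^-=Q_{-\eps/2}^{\bar p}$. By Lemma
\ref{flow}(b) and \eqref{inter},
$$e^{tA_s}\phi\leq Qe^{tA_s}\phi\leq RQe^{tA_s}\phi+\kappa
\leq e^{tA_{s'}}RQ\phi+\kappa.$$
By \eqref{Q1} and \eqref{Q2}, $Q\phi\leq Q^-Q_\eps^{\bar p}\phi$. Hence
$$RQ\phi\leq Q^-Q_\eps^{\bar p}\phi+\kappa\leq Q_\eps^{\bar p}\phi+\kappa,$$
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{CD}]
Changing the constants $H^\alp(\zeta')$ to $H^\alp(\zeta)$ accounts for the
first error term. It remains to change the diffusion coefficients, and we may
assume that $\delta>0$.

1) \emph{A sup-convolution on the grid.} Let $z\mapsto I_k\phi(y;z)$ be the
piecewise linear function which equals $\phi(y+ze_k)$ for $z\in s\Z$. Then
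$I_k\phi(y;z)=\EE\phi(y+Ze_k)$, where $Z$ is the random rounding of $z$ to
$s\Z$. It satisfies
\begin{align}
\label{round}
\EE Z=z,\qquad\EE Z^2\leq z^2+s|z|.
\end{align}
For $\kappa>0$ put
$$J_k\phi(y)=\max_{z\in\R}\Big\{I_k\phi(y;z)-z\,\bar p\cdot e_k
-\frac{z^2}{2\kappa}\Big\}\geq\phi(y).$$
Fix $y$ and a maximizer $z$. Using the same $z$ at neighbouring points, we get
$\EE\Delta_{s,i}\phi(y+Ze_k)\leq\Delta_{s,i}J_k\phi(y)$ for all $i$. For $i=k$
we claim more. For all $\sigma,\sigma'\geq0$,
\begin{align}
\label{Ishii}
\sigma'^2\,\EE\Delta_{s,k}\phi(y+Ze_k)\leq
\sigma^2\Delta_{s,k}J_k\phi(y)+8(\sigma-\sigma')^2/\kappa.
\end{align}
This plays the role of the matrix inequality in \cite[Theorem 3.2]{CIL}.

2) \emph{Proof of \eqref{Ishii}.} Let
\begin{gather*}
f(\xi)=I_k\phi(y;z+\xi)-I_k\phi(y;z)-(\bar p\cdot e_k+z/\kappa)\xi,\\
f_\pm^*=\max_\xi\Big\{f(\xi)-\frac{(\xi\mp s)^2}{2\kappa}\Big\}.
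\end{gather*}
Then $f(0)=0$, $f(\xi)\leq\xi^2/(2\kappa)$, and
$$s^2\EE\Delta_{s,k}\phi(y+Ze_k)=f(s)+f(-s),\qquad
s^2\Delta_{s,k}J_k\phi(y)=f_+^*+f_-^*.$$
Let $d\in[0,s)$ be such that $z+d\in s\Z$. If $d>0$, then $f$ is linear near
$0$, and so it vanishes on $[0,d]$. In all cases $f(\xi)=b(\xi-d)^+$ on
$[0,d+s]$ for some $b$. Moreover $b\leq2d/\kappa$. To see this, take $\xi=2d$
if $d>0$, and let $\xi\downarrow0$ if $d=0$.

Put $m=\max\{\kappa f(s)/s^2,-2\}\in[-2,1/2]$ and $\vartheta=1+m/2$. If
$b\leq0$, then $\vartheta s\in[0,s]$. If $b>0$, then $\vartheta s\in[s,s+d]$.
In both cases the formula for $f$ gives $f(\vartheta s)\geq\vartheta f(s)$.
Taking $\xi=\vartheta s$ in $f_+^*$, we find
$$\kappa f_+^*/s^2\geq\vartheta m-m^2/8=m+\tfrac38m^2.$$
With $c=\sigma'-\sigma$ it follows that
$$\frac\kappa{s^2}\big(\sigma'^2f(s)-\sigma^2f_+^*\big)
\leq c^2m+2c\,\sigma m-\tfrac38(\sigma m)^2
\leq\big(\tfrac12+\tfrac83\big)c^2\leq4c^2.$$
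Adding the corresponding inequality at $-s$ proves \eqref{Ishii}.

3) \emph{Conclusion.} Let $J=J_1\cdots J_K$. We repeat the proof of
\eqref{inter} with $J_k$ in place of $R$, changing the coefficient of
$\Delta_{s,k}$ for one $k$ at a time. By \eqref{Ishii} and (A1),
$$e^{tA_s^{\zeta'}}\phi\leq Je^{tA_s^{\zeta'}}\phi\leq e^{tA_s^\zeta}J\phi
+Ct\delta^2/\kappa+t\sup_\alp|H^\alp(\zeta)-H^\alp(\zeta')|.$$
To estimate $J\phi(y)$, choose the maximizers $z_k$ and their roundings $Z_k$
one after the other, and put $X=\sum_kZ_ke_k$. By \eqref{round},
\begin{align*}
J\phi(y)&=\EE\Big[\phi(y+X)-\bar p\cdot X-\sum_k\frac{z_k^2}{2\kappa}\Big]\\
&\leq Q_\eps^{\bar p}\phi(y)
+\sum_k\EE\Big[\frac C\eps(z_k^2+s|z_k|)-\frac{z_k^2}{2\kappa}\Big]
\leq Q_\eps^{\bar p}\phi(y)+C\frac{\kappa s^2}{\eps^2},
\end{align*}
provided that $\kappa\leq c_0\eps$ for a small $c_0$ depending on the stencil.
The lemma follows by taking $\kappa=\eps\min\{c_0,\sqrt t\,\delta/s\}$.
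\end{proof}

\end{document}
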